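\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}

\title[The first Pontrjagin class of toric manifolds]{The first Pontrjagin class and the Witten genus of toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the projective toric manifolds whose first Pontrjagin class is non-negative on all algebraic surfaces. It follows that every projective toric string manifold is a string boundary, so that its Witten genus vanishes. It also follows that \(\C P^n\) is the only projective toric manifold with positive second Chern character, which is the toric \(2\)-Fano conjecture.

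The vanishing result extends to all projective string manifolds which contain a rational curve with trivial normal bundle. We also show that every mass linear function on a Delzant polytope is fully mass linear.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the restrictions which a torus action puts on the first Pontrjagin class, and their consequences for the Witten genus. The Witten genus of a string manifold \(M\) is known to vanish in each of the following cases:
\begin{itemize}
\item \(S^1\) acts non-trivially on \(M\) and \(b_2(M)=0\) (Liu \cite{Liu95}).
\item \(SU(2)\) acts non-trivially on \(M\) (Dessai \cite{Des99}).
\item A torus of rank greater than \(b_2(M)\) acts effectively on \(M\) (Wiemeler \cite{Wie17}).
\end{itemize}
Toric manifolds are the first place to ask whether the hypothesis on \(b_2\) can be removed, since they have the largest possible torus symmetry and arbitrarily large \(b_2\). Motivated by the conjecture of Stolz \cite{Sto96} on positive Ricci curvature, Wiemeler \cite{Wie23} proved the vanishing for toric Fano manifolds. We prove it for all projective toric manifolds, and in a stronger form.

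\begin{theorem}[Theorem \ref{thm:string}]\label{intro:string}
Every projective toric string manifold of positive dimension bounds a string manifold. In particular, its Witten genus vanishes.
\end{theorem}

We obtain this from a classification, which is our main result. Call a class in \(H^4(X;\Q)\) on a projective manifold \(X\) \emph{nef} (\emph{positive}, respectively) if it is non-negative (positive, respectively) on every irreducible algebraic surface in \(X\).

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
Let \(X\) be a projective toric manifold. Then \(p_1(X)\) is nef if and only if
\[X\cong \C P^{m_1}\times\dots\times \C P^{m_s}\times X',\qquad s\geq 0,\quad m_i\geq 2,\]
where \(X'\) is a point or \(X'=P(\OO\oplus L)\) for a line bundle \(L\) over a projective toric manifold \(Y\) such that \(p_1(Y)+c_1(L)^2\) is nef.
\end{theorem}

Since \(p_1=2\ch_2\), this also settles a problem in algebraic geometry.

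\begin{cor}[Corollary \ref{cor:twofano}]\label{intro:twofano}
A projective toric manifold of complex dimension \(n\geq 2\) with positive second Chern character is isomorphic to \(\C P^n\).
\end{cor}

Fano manifolds with positive \(\ch_2\), called \(2\)-Fano manifolds, were introduced by de Jong and Starr \cite{dJS06,dJS07}. Araujo and Castravet \cite{AC13} asked for the toric ones, and the statement of the corollary was conjectured by Sano, Sato and Suyama \cite{SSS21}. To our knowledge it has been proved only in special cases. These include \(b_2\leq 3\) \cite{SS20} and Fano manifolds with \(n\leq 8\) \cite{SSS21}.

The closest work is that of Araujo, Beheshti, Castravet, Jabbusch, Makarova, Mazzon and Viswanathan \cite{ABC1,ABC2}. By results of Batyrev \cite{Bat91} and Chen, Fu and Hwang \cite{CFH14}, an open subset of \(X\) is a \(\C P^m\)-bundle with \(m\geq 1\). They treat Fano manifolds for which the least such \(m\) is at most \(2\) or at least \(n-2\). For small \(m\) they improve the bundle by birational modifications of \(X\).

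We start from the same open subset, but do not modify \(X\). Over a curve in the base, each coordinate line of \(\C P^m\) sweeps out a ruled surface with a circle action. Localization shows that the sum of the values of \(p_1(X)\) on these surfaces is never positive, and that every degenerate fiber makes it negative.

For \(m=1\) the torus action is not needed.

\begin{theorem}[Theorem \ref{thm:curve}]\label{intro:curve}
Let \(X\) be a projective manifold with \(p_1(X)\) nef. If \(X\) contains an immersed rational curve with trivial normal bundle, then a finite \'etale cover of \(X\) is a \(\C P^1\)-bundle. In particular, all Pontrjagin numbers of \(X\) vanish.
\end{theorem}

On a spin manifold a free rational curve has even anticanonical degree, and the theorem applies if the least possible value \(2\) occurs. So it proves the conjecture of Stolz for all string Fano manifolds with such a curve. We also deduce the vanishing of the Witten genus for string complete intersections of ample divisors in projective toric manifolds (Corollary \ref{cor:ci}). For other results on complete intersections see \cite{Xia17,Wie24}.

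The second topic of \cite{Wie17} is the extent to which the cohomology ring of a torus manifold controls its Pontrjagin classes. In general the cohomology ring of a toric manifold does not even determine its homotopy type \cite{FGIL26}. Localization for the same circles as above gives the following positive result.

\begin{theorem}[Theorem \ref{thm:bundle}]\label{intro:bundle}
Let \(E\to\C P^1\) be a bundle whose fiber is a projective toric manifold \(X\) and whose structure group is the torus of \(X\). Then every isomorphism \(H^*(E;\R)\to H^*(X\times\C P^1;\R)\) of graded \(H^*(\C P^1;\R)\)-algebras which induces the identity on \(H^*(X;\R)\) preserves the Chern classes, and hence the Pontrjagin classes.
\end{theorem}

In terms of polytopes, we show that every mass linear function is fully mass linear (Corollary \ref{cor:mass}). This answers a question of McDuff and Tolman \cite{McD11,MT13}, who proved it in dimensions up to four.

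Projectivity is used in the proof of Theorem \ref{intro:main}. We do not decide whether the Witten genus vanishes for non-projective toric or for quasitoric string manifolds.

The paper is organized as follows. Section \ref{sec:prelim} collects facts on toric manifolds and ruled surfaces. Section \ref{sec:nef} contains the proofs of Theorem \ref{intro:main} and Corollary \ref{intro:twofano}. The results on the Witten genus are proved in Section \ref{sec:witten}, and those on toric bundles in Section \ref{sec:bundles}.

\section{Preliminaries}\label{sec:prelim}

Our reference for toric varieties is \cite{CLS11}. Let \(X\) be a smooth projective toric variety of complex dimension \(n\), with fan in the lattice \(N\). For a ray \(\rho\) of the fan let \(x_\rho\in N\) be its primitive generator, \(D_\rho\) the invariant divisor and \(u_\rho\in H^2(X;\Z)\) its class. The \(u_\rho\) generate the cohomology ring, and
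\[c(X)=\prod_\rho(1+u_\rho),\qquad p_1(X)=\sum_\rho u_\rho^2.\]

We say that a set \(B\) of rays \emph{is a cone} if it spans a cone of the fan. In this case \(O(B)\) denotes the corresponding orbit and \(V(B)=\bigcap_{\rho\in B}D_\rho\) its closure. We write \(u_B=\prod_{\rho\in B}u_\rho\). This class is zero if \(B\) is not a cone.

We identify \(\xi\in N\) with a one-parameter subgroup of the torus. It fixes the points of \(O(B)\) if and only if
\begin{equation}\label{eq:weights}
\xi=\sum_{\rho\in B}w_\rho x_\rho
\end{equation}
for some integers \(w_\rho\). At such a point the weight of \(\xi\) on \(\OO(D_\rho)\), with its natural linearization, is \(w_\rho\) for \(\rho\in B\) and zero for \(\rho\notin B\).

A \emph{primitive collection} is a minimal set of rays which is not a cone. The next lemma is due to Batyrev \cite{Bat91}.

\begin{lemma}\label{lem:batyrev}
If \(n>0\), there is a primitive collection \(I\) with \(\sum_{\rho\in I}x_\rho=0\).
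\end{lemma}
\begin{proof}
Choose an ample divisor \(\sum a_\rho D_\rho\) with all \(a_\rho>0\). Among the non-trivial relations \(\sum c_\rho x_\rho=0\) with integers \(c_\rho\geq0\), choose one which minimizes \(\sum a_\rho c_\rho\). Its support is not a cone, so it contains a primitive collection \(I\).

Write \(\sum_{\rho\in I}x_\rho=\sum b_\rho x_\rho\), where the integers \(b_\rho\geq 0\) are supported on a cone. Ampleness gives \(\sum a_\rho b_\rho<\sum_{\rho\in I}a_\rho\). Substituting this expression into the chosen relation yields a non-negative relation of smaller degree, which must be trivial. Hence all \(b_\rho\) vanish.
\end{proof}

Now let \(C\) be a smooth projective curve, and let \(\C^*\) act on \(\C P^1\times C\) by multiplication on the first factor. Let \(S\) be obtained from \(\C P^1\times C\) by successively blowing up fixed points. Denote by \(C_+\) and \(C_-\) the strict transforms of \(\{0\}\times C\) and \(\{\infty\}\times C\). These are fixed curves with normal weights \(1\) and \(-1\).

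Blowing up a point of \(C_\pm\) creates one isolated fixed point, with weights \((1,-1)\). Blowing up a point with weights \((\alpha,-\beta)\) replaces it by two points with weights \((\alpha,-\alpha-\beta)\) and \((\alpha+\beta,-\beta)\). Hence every fixed point \(p\notin C_+\cup C_-\) is isolated, and the product \(e_p\) of its weights satisfies
\[e_p<0.\]

\begin{lemma}\label{lem:surface}
Let \(L\) be an equivariant line bundle over \(S\), with weights \(\mu_\pm\) over \(C_\pm\) and \(\mu_p\) over the isolated fixed points \(p\).
\begin{enumerate}
\item If \(\mu_+=\mu_-\), then \(L^2\leq 0\) and
\(\displaystyle L\cdot C_+-L\cdot C_-=\sum_p\frac{\mu_+-\mu_p}{e_p}.\)
\item If \(\mu_+=\mu_-+1\), then \(L^2\leq L\cdot C_++L\cdot C_-\).
\end{enumerate}
\end{lemma}
\begin{proof}
Let \(\lambda\) be the equivariant first Chern class of \(L\), and let \(t\) be the generator of \(H^2(BS^1;\Z)\). The localization formula \cite{AB84}, applied to \((\lambda-\mu_+t)(\lambda-\mu_-t)\), gives
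\[L^2=(\mu_+-\mu_-)(L\cdot C_++L\cdot C_-)+\sum_p\frac{(\mu_p-\mu_+)(\mu_p-\mu_-)}{e_p}.\]
In both cases no integer lies strictly between \(\mu_-\) and \(\mu_+\). So all numerators are non-negative, and both inequalities follow. The identity in (1) is the localization formula for \(\lambda-\mu_+t\), whose integral over \(S\) is zero.
\end{proof}

\section{Toric manifolds with nef first Pontrjagin class}\label{sec:nef}

Let \(X\) be a projective toric manifold of dimension \(n>0\). Fix a primitive collection \(I\) as in Lemma \ref{lem:batyrev} and number its rays by \(0,\dots,m\), so that \(m\geq1\) and
\[x_0+\dots+x_m=0.\]
The vectors \(x_1,\dots,x_m\) form a basis of a direct summand \(N'\) of \(N\). Choose a splitting \(N=N'\oplus\bar N\), and let \(\bar T\) be the torus of \(\bar N\). The proper subsets of \(I\) form the fan of \(\C P^m\) in \(N'\). Hence they define an open subset
\[U=\C P^m\times\bar T\subset X.\]
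The divisors \(D_0,\dots,D_m\) meet \(U\) in the coordinate hyperplanes, and all other \(D_\rho\) are disjoint from \(U\).

For \(a\in I\) put \(F_a=V(I\setminus\{a\})\). It is the closure of \(\{q_a\}\times\bar T\), where \(q_a\in\C P^m\) is the \(a\)-th coordinate point. Since \(I\) is not a cone, \(F_a\cap D_a=\emptyset\).

Let \(C\) be a smooth projective curve and \(\gamma:C\dashrightarrow\bar T\) a rational map. Then \((q_a,\gamma)\) extends to a morphism \(s_a:C\to F_a\). We put
\[n_{aj}=\deg s_a^*\OO(D_j),\qquad n_a=\sum_{j\in I}n_{aj}.\]
Note that \(n_{aa}=0\).

For \(a\neq b\) in \(I\) let \(\ell_{ab}\subset\C P^m\) be the line through \(q_a\) and \(q_b\), with affine coordinate \(z_b/z_a\). The one-parameter subgroup \(x_b\) acts on it by multiplication. The rational map
\[\mathrm{id}\times\gamma:\ell_{ab}\times C\dashrightarrow X\]
is equivariant for \(x_b\). The points of indeterminacy of an equivariant rational map on a smooth surface form a finite invariant set, so they are fixed. By blowing them up repeatedly we get a surface \(S_{ab}\) as in Section \ref{sec:prelim}, with an equivariant morphism
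\[f:S_{ab}\to V(I\setminus\{a,b\})\subset X.\]
It restricts to \(s_a\) on \(C_+\) and to \(s_b\) on \(C_-\).

\begin{prop}\label{prop:key}
For \(a\neq b\) the following hold.
\begin{enumerate}
\item \(\langle f^*p_1(X),[S_{ab}]\rangle\leq n_a+n_b\).
\item \(n_{ab}+n_{ba}\leq 0\), with equality if and only if \(f\) maps all fixed points of \(S_{ab}\) to \(F_a\cup F_b\).
\end{enumerate}
\end{prop}
\begin{proof}
We compute the weights of \(x_b\) from \eqref{eq:weights}. On \(F_a\) the bundle \(\OO(D_b)\) has weight \(1\), and all other \(\OO(D_\rho)\) have weight \(0\). On \(F_b\) we use \(x_b=-\sum_{j\in I\setminus\{b\}}x_j\). There \(\OO(D_j)\) has weight \(-1\) for \(j\in I\setminus\{b\}\), and all other \(\OO(D_\rho)\) have weight \(0\).

Thus \(f^*\OO(D_\rho)\) has \(\mu_+=\mu_-+1\) if \(\rho\in I\), and \(\mu_+=\mu_-\) if \(\rho\notin I\). Lemma \ref{lem:surface} gives
\[(f^*D_j)^2\leq n_{aj}+n_{bj}\quad(j\in I),\qquad (f^*D_\rho)^2\leq 0\quad(\rho\notin I).\]
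Summing over all rays proves (1).

For (2) consider \(L=f^*\OO(D_b-D_a)\). It has weight \(1\) at every point which is mapped to \(F_a\cup F_b\). In particular \(\mu_+=\mu_-=1\). A point of \(V(I\setminus\{a,b\})\) outside \(F_a\cup F_b\) lies on neither \(D_a\) nor \(D_b\), so \(L\) has weight \(0\) at the remaining fixed points. Moreover \(L\cdot C_+=n_{ab}\) and \(L\cdot C_-=-n_{ba}\). Hence Lemma \ref{lem:surface}(1) gives
\[n_{ab}+n_{ba}=\sum_{p:\ f(p)\notin F_a\cup F_b}\frac1{e_p}.\]
Every term of this sum is negative.
\end{proof}

\begin{theorem}\label{thm:main}
Let \(X\) be a projective toric manifold. Then \(p_1(X)\) is nef if and only if
\[X\cong \C P^{m_1}\times\dots\times \C P^{m_s}\times X',\qquad s\geq 0,\quad m_i\geq 2,\]
where \(X'\) is a point or \(X'=P(\OO\oplus L)\) for a line bundle \(L\) over a projective toric manifold \(Y\) such that \(p_1(Y)+c_1(L)^2\) is nef.
\end{theorem}
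\begin{proof}
The bundle \(\pi:P(\OO\oplus L)\to Y\) is the sphere bundle of \(L\oplus\R\). Therefore
\begin{equation}\label{eq:p1bundle}
p_1(P(\OO\oplus L))=\pi^*\bigl(p_1(Y)+c_1(L)^2\bigr).
\end{equation}
Pull-backs of nef classes are nef, so the condition is sufficient.

Now assume that \(p_1(X)\) is nef and \(n>0\). We keep the notation introduced above. For every \(\gamma\), Proposition \ref{prop:key} gives \(n_a+n_b\geq0\) for all \(a\neq b\). It also gives
\[\sum_{a<b}(n_a+n_b)=m\sum_an_a=m\sum_{a<b}(n_{ab}+n_{ba})\leq0.\]
Consequently
\begin{equation}\label{eq:equal}
n_a+n_b=0\quad\text{and}\quad n_{ab}+n_{ba}=0\qquad\text{for all }a\neq b\text{ and all }\gamma.
\end{equation}

\emph{Step 1: A maximal cone which contains \(I\setminus\{a,b\}\) contains \(a\) or \(b\).}
Suppose that \(\sigma\) is a counterexample. Then the torus fixed point \(O(\sigma)\) does not lie in \(F_a\cup F_b\). Choose a lattice point \(v=(v',\bar v)\in N'\oplus\bar N\) in the interior of \(\sigma\). Let \(\gamma:\C P^1\dashrightarrow\bar T\) be the one-parameter subgroup \(\bar v\).

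Choose \(q\in\ell_{ab}\setminus\{q_a,q_b\}\). For \(z\in\C^*\) the point
\[v(z)\cdot(q,1)=(v'(z)q,\bar v(z))\]
lies in \(f(S_{ab})\). As \(z\to0\) it converges to \(O(\sigma)\). Hence the preimage of \(O(\sigma)\) in \(S_{ab}\) is non-empty, closed and \(\C^*\)-invariant, and so it contains a fixed point. By Proposition \ref{prop:key}(2) we get \(n_{ab}+n_{ba}<0\), contradicting \eqref{eq:equal}.

\emph{Step 2: \(X\) is a \(\C P^m\)-bundle.}
Consider a maximal cone of the form \((I\setminus\{a\})\cup\tau\) with \(\tau\cap I=\emptyset\). Such cones exist. By Step 1, its neighbor across the wall which omits \(b\in I\setminus\{a\}\) is \((I\setminus\{b\})\cup\tau\). Its neighbor across a wall which omits a ray of \(\tau\) still contains \(I\setminus\{a\}\).

Any two maximal cones are connected by a sequence of wall crossings. So all maximal cones have this form, and the set of \(\tau\) which occur does not depend on \(a\). These \(\tau\) project isomorphically to the maximal cones of the fan of \(F_a\) in \(N/N'\). In other words, the fan of \(X\) is split by the fan of \(\C P^m\) and the fan of \(Y=F_0\). By \cite[Sections 3.3 and 7.3]{CLS11},
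\[X=P(L_0\oplus\dots\oplus L_m)\]
is the bundle of lines in a sum of line bundles over \(Y\). Here \(F_a=P(L_a)\) and \(\OO(D_j)|_{F_a}=L_a^{-1}\otimes L_j\).

If \(m=1\), then \(X=P(\OO\oplus L)\). Restricting \eqref{eq:p1bundle} to a section shows that \(p_1(Y)+c_1(L)^2\) is nef, and we are done.

\emph{Step 3: If \(m\geq2\), then the bundle is trivial.}
Since \(I\) has at least three elements, \eqref{eq:equal} implies \(n_a=0\) for all \(a\). The map \(\gamma\) extends to a morphism \(C\to Y\). Let \(d_j\) be the degree of the pull-back of \(L_j\) to \(C\). Then
\[n_a=\sum_jd_j-(m+1)d_a,\]
so \(d_0=\dots=d_m\).

Thus the \(L_j\) have the same degree on every irreducible curve in \(Y\) which meets \(\bar T\). Such curves span \(H_2(Y;\Q)\), because they include general complete intersections of very ample divisors and \(H^*(Y;\Q)\) is generated by divisors. Since \(\operatorname{Pic}(Y)=H^2(Y;\Z)\) is torsion-free, the \(L_j\) are isomorphic.

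Hence \(X\cong\C P^m\times Y\). The class \(p_1(Y)\) is the restriction of \(p_1(X)\) to \(\{\mathrm{pt}\}\times Y\), so it is nef. The theorem follows by induction on \(n\).
\end{proof}

\begin{cor}\label{cor:twofano}
A projective toric manifold \(X\) of complex dimension \(n\geq 2\) with positive second Chern character is isomorphic to \(\C P^n\).
\end{cor}
\begin{proof}
We apply Theorem \ref{thm:main}. If \(X\) is a product of two manifolds of positive dimension, then \(p_1(X)\) vanishes on a product of two curves. If \(X=P(\OO\oplus L)\), then by \eqref{eq:p1bundle} it vanishes on the preimage of a curve in \(Y\). The only remaining case is \(X=\C P^n\).
\end{proof}

\section{Vanishing results for the Witten genus}\label{sec:witten}

Recall that a spin manifold is string if the class \(\frac12p_1\) vanishes. The coefficients of the Witten genus are rational linear combinations of Pontrjagin numbers, see \cite{HBJ92}.

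\begin{theorem}\label{thm:string}
Let \(X\) be a projective toric manifold of positive dimension with \(p_1(X)=0\). Then \(X\cong P(\OO\oplus L)\) for a line bundle \(L\) over a projective toric manifold \(Y\) with \(p_1(Y)+c_1(L)^2=0\). If \(X\) is string, then it bounds a string manifold, and its Witten genus vanishes.
\end{theorem}
\begin{proof}
We have \(p_1(\C P^m)\neq0\) for \(m\geq2\). So the first claim follows from Theorem \ref{thm:main} and \eqref{eq:p1bundle}.

The manifold \(X\) is the boundary of the disc bundle \(W\) of \(L\oplus\R\). Since \(X\to Y\) has a section, the restriction \(H^*(W)\to H^*(X)\) is injective for all coefficients. So if \(w_2(X)\) and \(\frac12p_1(X)\) vanish, the same holds for \(W\). The string structure of \(X\) is unique because \(X\) is simply connected and \(H^3(X;\Z)=0\). Hence it extends over \(W\).
\end{proof}

In particular, the refinement of the Witten genus with values in topological modular forms vanishes as well.

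The base \(Y\) need not be a bundle. For example, let \(k\geq2\) be even and let \(Y\) be a toric blow-up of \(\C P^2\) in \(k+1\) points, so that \(p_1(Y)=-3k\). In the standard diagonal basis of \(H^2(Y;\Z)\) the vector
\[c_1(L)=(k+1;k-1,1,\dots,1)\]
is characteristic and has square \(3k\). Then \(P(\OO\oplus L)\) is a toric string manifold of complex dimension \(3\) with \(b_2=k+3\).

\begin{cor}
Let \(X\) be a projective string manifold of positive dimension on which a connected reductive group acts algebraically with a dense orbit. Then the Witten genus of \(X\) vanishes.
\end{cor}
\begin{proof}
If the group acts through a torus, then \(X\) is toric. Otherwise \(SU(2)\) acts non-trivially on \(X\), and Dessai's theorem \cite{Des99} applies.
\end{proof}

\begin{cor}\label{cor:ci}
Let \(Z\) be a smooth complete intersection of ample divisors \(H_1,\dots,H_c\), \(c\geq1\), in a projective toric manifold \(X\). If \(Z\) is string and \(\dim Z>0\), then the Witten genus of \(Z\) vanishes. If moreover \(\dim_\C Z\geq4\), then \(X\) is a projective space.
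\end{cor}
\begin{proof}
For \(\dim_\C Z\leq3\) all Pontrjagin numbers of \(Z\) are zero. For \(\dim_\C Z\geq4\) the restriction \(H^4(X;\Q)\to H^4(Z;\Q)\) is injective by the Lefschetz theorem \cite[Theorem 7.1.1]{Laz04}. Hence \(p_1(X)=\sum H_j^2\), which is positive. By Corollary \ref{cor:twofano}, \(X\) is a projective space. The Witten genus of a string complete intersection in a projective space vanishes by a theorem of Landweber and Stong, see \cite[Section 6.3]{HBJ92}.
\end{proof}

Next we drop the torus action. The idea of evaluating \(\ch_2\) on families of rational curves goes back to \cite{dJS07,AC12}.

\begin{theorem}\label{thm:curve}
Let \(X\) be a projective manifold with \(p_1(X)\) nef. Assume that there is an immersion \(f_0:\C P^1\to X\) with trivial normal bundle. Then a finite \'etale cover of \(X\) is a \(\C P^1\)-bundle over a projective manifold. In particular, all Pontrjagin numbers of \(X\) vanish.
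\end{theorem}
\begin{proof}
We may assume \(n=\dim X\geq2\). The space of stable maps of genus zero to \(X\) is projective \cite{FP97}, and it is smooth of dimension \(n-1\) at \(f_0\). Let \(H\) be the irreducible component which contains \(f_0\). We claim that every \(h\in H\) is an immersion of \(\C P^1\) with trivial normal bundle.

Join \(h\) to \(f_0\) by an irreducible curve. After a finite base change we get a family of stable maps over a smooth projective curve \(C\). The minimal resolution of its total space is a smooth surface \(S\) with morphisms \(\pi:S\to C\) and \(g:S\to X\). The fibers of \(\pi\) are reduced trees of rational curves.

Let \(K=K_{S/C}\), and let \(\delta\) be the total number of nodes of the fibers. Then \(K^2=-\delta\). A component \(E\) of a fiber which is contracted by \(g\) contains at least two nodes, by stability and minimality of the resolution. So \(K\cdot E\geq0\).

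Since the fibers are reduced, the sheaf of vector fields tangent to them is \(\OO(-K)\). The map \(\OO(-K)\to g^*TX\) vanishes along an effective divisor \(V\), possibly zero, which consists of contracted components of fibers. The saturation of its image is the line bundle \(A=\OO(-K+V)\). Since \(V^2\leq0\), we have
\[A^2=-\delta-2K\cdot V+V^2\leq-\delta.\]

The quotient \(g^*TX/A\) is torsion-free, and it is trivial on the generic fiber of \(\pi\). So it has a filtration with quotients \(M_i\otimes\mathcal I_{Z_i}\). Here \(M_i\) is a line bundle of degree zero on the general fiber, and \(\mathcal I_{Z_i}\) is the ideal of a finite subscheme. The Hodge index theorem gives \(M_i^2\leq0\). Therefore
\[0\leq\langle g^*p_1(X),[S]\rangle=A^2+\sum_i\bigl(M_i^2-2\operatorname{length}Z_i\bigr)\leq-\delta-2\sum_i\operatorname{length}Z_i.\]

Hence all fibers of \(\pi\) are smooth, \(V=0\), and all \(Z_i\) are empty. It follows that \(\OO(-K)\) is a subbundle of \(g^*TX\). On each fiber the quotient is an iterated extension of trivial line bundles, so it is trivial. This proves the claim.

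An immersion with trivial normal bundle is unobstructed, and it has no automorphisms as a stable map. So \(H\) is smooth and carries a universal family \(\mathcal U\to H\) with fibers \(\C P^1\). Triviality of the normal bundles says that the evaluation map \(\mathcal U\to X\) has invertible differential. Since \(\mathcal U\) is compact, this map is a finite covering.

Finally, the structure group of \(\mathcal U\to H\) reduces from \(PGL_2(\C)\) to \(SO(3)\). So \(\mathcal U\) bounds a disc bundle. Its Pontrjagin numbers vanish, and hence so do those of \(X\).
\end{proof}

\section{An application to toric bundles}\label{sec:bundles}

In this section we localize on \(X\) itself, again with respect to the circles \(x_\rho\). Cohomology has real coefficients.

\begin{lemma}\label{lem:powers}
Let \(\gamma_\rho\) be real numbers such that
\begin{equation}\label{eq:deriv}
\sum_{\rho\in B}\gamma_\rho u_{B\setminus\{\rho\}}=0\quad\text{in }H^*(X)
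\end{equation}
for every set \(B\) of rays which is not a cone. Then \(\sum_\rho\gamma_\rho u_\rho^k=0\) for all \(k\geq0\).
\end{lemma}
\begin{proof}
Let \(\mathcal B\) be the collection of all minimal linearly dependent sets \(B\) of rays such that \(B\setminus\{\rho\}\) is a cone for some \(\rho\in B\). For such \(B\) and \(\rho\) there is a unique relation \(\sum_{j\in B}\ell_jx_j=0\) with \(\ell_\rho=-1\). Its coefficients are non-zero integers.

This relation does not depend on \(\rho\). Indeed, suppose that \(B\setminus\{\rho'\}\) is a cone as well. The two relations are proportional and integral, so \(\ell_{\rho'}=\pm1\). If \(\ell_{\rho'}=1\), then for large \(r\) the vector \(x_\rho+r\sum_{j\in B\setminus\{\rho,\rho'\}}x_j\) lies in both cones but not in their common face. This is impossible, so \(\ell_{\rho'}=-1\).

The relation defines a linear form \(\ell_B\) on \(H^2(X)\), with \(\ell_B(u_j)=\ell_j\) for \(j\in B\) and \(\ell_B(u_j)=0\) otherwise.

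Fix a ray \(\rho\) and let \(S^1\) act through \(x_\rho\). By \eqref{eq:weights}, the components of the fixed point set are \(D_\rho\) and the \(V(B\setminus\{\rho\})\), where \(\rho\in B\in\mathcal B\) and \(B\setminus\{\rho\}\) is a cone. The equivariant Euler classes of their normal bundles are \(u_\rho+t\) and \(\prod_{j\in B\setminus\{\rho\}}(u_j+\ell_jt)\), respectively.

For \(h\in H^2(X)\) let \(\hat h\) be the equivariant lift which has weight zero on \(D_\rho\). It restricts to \(h+\ell_B(h)t\) on \(V(B\setminus\{\rho\})\). This follows from \eqref{eq:weights} for \(h=u_j\), and in general by linearity. Let \(0\leq k\leq n\). We apply the localization formula to \(\hat h^{n-k}\) and put \(t=1\):
\[\int_Xh^{n-k}=\int_X\frac{u_\rho h^{n-k}}{1+u_\rho}+\sum_{\rho\in B\in\mathcal B}\int_X\frac{u_{B\setminus\{\rho\}}\,(h+\ell_B(h))^{n-k}}{\prod_{j\in B\setminus\{\rho\}}(u_j+\ell_j)}.\]
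The terms for which \(B\setminus\{\rho\}\) is not a cone are zero.

Since \(u_B=0\) and \(\ell_\rho=-1\), we have \(u_{B\setminus\{\rho\}}/(u_\rho+\ell_\rho)=-u_{B\setminus\{\rho\}}\). So the formula can be written as
\[(-1)^{k-1}\int_Xu_\rho^kh^{n-k}=\sum_{\rho\in B\in\mathcal B}\int_Xu_{B\setminus\{\rho\}}R_B,\qquad R_B=\frac{(h+\ell_B(h))^{n-k}}{\prod_{j\in B}(u_j+\ell_j)}.\]
The class \(R_B\) does not depend on \(\rho\). Multiply by \(\gamma_\rho\) and sum over all rays. By \eqref{eq:deriv} the right hand side vanishes. The powers \(h^{n-k}\) span \(H^{2n-2k}(X)\), so the lemma follows from Poincar\'e duality.
\end{proof}

In particular, under the hypothesis of the lemma,
\begin{equation}\label{eq:chern}
\sum_\rho\gamma_\rho\prod_{j\neq\rho}(1+u_j)=c(X)\sum_\rho\frac{\gamma_\rho}{1+u_\rho}=0.
\end{equation}

\begin{theorem}\label{thm:bundle}
Let \(E\to\C P^1\) be a bundle whose fiber is a projective toric manifold \(X\) and whose structure group is the torus of \(X\). Let \(\Phi:H^*(E)\to H^*(X\times\C P^1)\) be an isomorphism of graded \(H^*(\C P^1)\)-algebras which induces the identity on \(H^*(X)\). Then \(\Phi(c(E))=c(X\times\C P^1)\).
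\end{theorem}
\begin{proof}
Let \(U_\rho\in H^2(E)\) be the class of the subbundle with fiber \(D_\rho\), and let \(y\) generate \(H^2(\C P^1)\). Then \(c(E)=c(\C P^1)\prod_\rho(1+U_\rho)\), and \(\Phi(U_\rho)=u_\rho+\gamma_\rho y\) for some \(\gamma_\rho\in\R\).

If \(B\) is not a cone, then \(\prod_{\rho\in B}U_\rho=0\). Applying \(\Phi\) and taking the coefficient of \(y\) gives \eqref{eq:deriv}. Now \eqref{eq:chern} shows that \(\prod_\rho(1+u_\rho+\gamma_\rho y)=c(X)\).
\end{proof}

Finally, consider the Delzant polytopes
\[P(h)=\{z:\ \langle z,x_\rho\rangle\geq-h_\rho\text{ for all }\rho\},\]
where \(h=(h_\rho)\) varies in the open cone on which their normal fan is the fan of \(X\). A linear function \(H\) of \(z\) is \emph{mass linear} if its value at the barycenter of \(P(h)\) is a linear function of \(h\) \cite{MT10}. It is \emph{fully mass linear} if it takes the same value at the barycenters of the \(d\)-skeleta of \(P(h)\) for all \(0\leq d\leq n\). Here the faces carry their lattice volumes. The second notion arose from work of Shelukhin \cite{She10}. The translation into cohomology in the following proof is due to McDuff \cite{McD11}.

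\begin{cor}\label{cor:mass}
Every mass linear function on a Delzant polytope is fully mass linear.
\end{cor}
\begin{proof}
The functions \(v(h)=\vol P(h)\) and \(v_H(h)=\int_{P(h)}H\) are polynomials. By assumption \(v_H=\lambda v\) with \(\lambda=\sum\gamma_\rho h_\rho\).

Let \(\partial_B=\prod_{\rho\in B}\partial/\partial h_\rho\). Then \(\partial_Bv\) and \(\partial_Bv_H\) are the integrals of \(1\) and \(H\) over the face of \(P(h)\) given by \(B\). Both vanish if \(B\) is not a cone. Since \(n!\,v=\int_X(\sum h_\rho u_\rho)^n\), a homogeneous polynomial in the \(\partial/\partial h_\rho\) annihilates \(v\) if and only if the same polynomial in the \(u_\rho\) vanishes in \(H^*(X)\). We have
\[\partial_Bv_H=\lambda\,\partial_Bv+\sum_{\rho\in B}\gamma_\rho\partial_{B\setminus\{\rho\}}v.\]

If \(B\) is not a cone, this identity gives \eqref{eq:deriv}. Now sum it over all \(B\) with \(n-d\) elements. The last terms add up to zero, because they correspond to a homogeneous component of \eqref{eq:chern}. So the integral of \(H\) over the \(d\)-skeleton is \(\lambda\) times the volume of the \(d\)-skeleton.
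\end{proof}

\end{document}
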